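\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{cl}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Discrepancy Rounding over Arbitrary Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Partial coloring is the basic tool for rounding linear programs by discrepancy. Its known forms apply to the cube and to polytopes that resemble it, such as matroid polytopes. We prove a partial coloring theorem for every polytope and every norm. If a $k$-dimensional polytope is covered by $2^{O(k)}$ balls of radius $r$, then any of its points can be moved by $O(r)$ to a face of dimension at most $k/2$, without increasing a given linear cost. The algorithm minimizes the cost inside a randomly placed ball.

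As a consequence, one polynomial time algorithm rounds over every $0/1$ polytope that has an optimization oracle, and in every norm. It preserves the cost, or all marginals, and its error is $O(\log n)$ times the best guarantee of any face-preserving rounding, efficient or not. As applications, we combine unrelated rounding theorems, transfer discrepancy bounds in any norm to matroid bases, and extend Spencer's theorem to all $0/1$ polytopes.
\end{abstract}

\section{Introduction}

Many approximation algorithms follow the same plan. The objects of interest, say spanning trees, matchings or flows, are the vertices of a polytope $P$ over which one can optimize, and some side constraints make the problem hard. One solves a linear program to get a point $x\in P$ that meets the side constraints. One then looks for a vertex that costs no more than $x$ and violates them only slightly. Randomized rounding, iterated rounding~\cite{LRS11} and discrepancy rounding~\cite{B10,LM12} are three ways to take this last step.

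Bansal and Nagarajan~\cite{BN16} set the goal of one method that would subsume the others. Towards it, they extended the discrepancy algorithm of Lovett and Meka to matroid polytopes. Bansal~\cite{B19} later added concentration bounds to any iterated rounding algorithm that leaves a constant fraction of its degrees of freedom unused. Both results rest on a rank count: the tight constraints must be far fewer than the fractional variables.

This count fails for matchings, for flows and for the intersection of two matroids. The usual discrepancy bounds fail there too, since a long even cycle has only two perfect matchings. So a method that covers all polytopes cannot promise these bounds. It can only hope to compete with the best bound that is true for the polytope and the side constraints at hand.

\paragraph{Our Results:}
We give such a method. It uses $P$ only through linear optimization, and the side constraints only through the norm that they define. On $0/1$ polytopes it is within a factor $O(\log n)$ of the best possible guarantee. In other words, every rounding theorem of the above kind, however it was proved, becomes an efficient cost-preserving algorithm at a logarithmic loss. To our knowledge, a statement of this type was known only for the cube.

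We recall the earlier results in \S\ref{sec:prelim} and state ours in \S\ref{sec:results}.

\subsection{Preliminaries}\label{sec:prelim}

For a polytope $P\subseteq\R^n$ and $x\in P$, let $P(x)$ be the smallest face containing $x$. Let $\lin P$ be the linear span of $P-P$. A \emph{$0/1$ polytope} has all its vertices in $\{0,1\}^n$. Errors are measured in a norm $\|\cdot\|$, which we allow to vanish on a subspace. The standard example is $\|z\|=\|Az\|_\infty$, where the rows of $A$ are the side constraints. The \emph{rounding error} of $P$ is
\[
\rho(P)\;:=\;\max_{x\in P}\ \min\{\|v-x\| : v \text{ is a vertex of } P(x)\}.
\]
This is the best guarantee of any face-preserving rounding, in the sense of~\cite{LS18,STVZ25}, with no limit on running time. Any randomized rounding that preserves marginals gives an upper bound on $\rho(P)$, because its output lies in $P(x)$. So does any theorem that provides, for each linear cost, a nearby vertex no more expensive than $x$, because $x$ is then a convex combination of nearby vertices. The maximum over $x$ is needed: even for the cube, it is NP-hard to approximate the distance from a given point to the nearest vertex~\cite{CNN11}.

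\paragraph{Partial Coloring:}
The following form of the method is due to Rothvoss~\cite{R14} and Reis and Rothvoss~\cite{RR23}, building on~\cite{Sp85,Gl89,Gi97,B10,LM12}. Another algorithm appears in~\cite{ES18}.

\begin{theorem}[\cite{R14,RR23}]\label{th:cube}
Let $K\subseteq\R^n$ be symmetric and convex with Gaussian measure at least $e^{-\alpha n}$. Given $x\in[0,1]^n$, one can efficiently find $y\in[0,1]^n$ with at most $n/2$ fractional coordinates and $y-x\in O_\alpha(1)\cdot K$.
\end{theorem}

\paragraph{Hereditary Discrepancy:}
Let $h_s$ be the maximum of $\min_{\pm}\|\sum_{i\in S}\pm e_i\|$ over sets $S$ of at most $s$ coordinates. Lov\'asz, Spencer and Vesztergombi~\cite{LSV86} showed that a point of the cube with $s$ fractional coordinates is within distance $h_s$ of a vertex of its face. Their proof works in any norm. Hence $h_n/2\le\rho([0,1]^n)\le h_n$. Bansal~\cite{B10} gave an algorithm that competes with $h_n$ for linear constraints. Dadush, Nikolov, Talwar and Tomczak-Jaegermann extended this to all norms.

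\begin{theorem}[\cite{DNTT18}]\label{th:dntt}
In any norm, one can efficiently find signs with $\|\sum_{i=1}^n\pm e_i\|\le O(\log n)\cdot h_n$.
\end{theorem}

\paragraph{Matroid Rounding:}
For $a_j\in\R^n$, write $W_j(x)=\sum_i a_{ji}^2\min\{x_i,1-x_i\}^2$.

\begin{theorem}[\cite{BN16}]\label{th:bn}
There is a constant $K_0$ such that the following holds for $n>K_0$ and $m\le 2^n$. Let $x$ lie in a matroid polytope and let $\sum_{j=1}^m e^{-\lambda_j^2/K_0}<n/16$. One can efficiently find a point $y$ of the polytope with $\Omega(n)$ integral coordinates and $|\ip{a_j}{y-x}|\le\lambda_j\sqrt{W_j(x)}+\|a_j\|_2/n^2$ for all $j$.
\end{theorem}

\paragraph{Limits of these methods:}
The proof of Theorem~\ref{th:cube} takes a union bound over sets of tight facets, and uses that the cube has only $2n$ facets. Theorem~\ref{th:dntt} depends on it. Theorem~\ref{th:bn} allows exponentially many facets, but it needs the rank count and an explicit list of side constraints. Recent work gives sharp bounds in special settings, such as the Koml\'os bound for the cube~\cite{GFL26}, and new results for matroid bases~\cite{BLRT26,Er26}. The reductions in~\cite{LS18,STVZ25} apply to general polytopes. They add a cost guarantee to a face-preserving algorithm, which must already be available.

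\subsection{Our Results and techniques}\label{sec:results}

Let $N(F,r)$ be the least number of balls of radius $r$, centered in $F$, that cover $F$. A cover with arbitrary centers can be recentered in $F$ by doubling the radius.

In algorithmic statements the polytope is given by a linear optimization oracle, and the norm by an oracle that evaluates it to any requested precision. Vertices and input numbers are rational with at most $L$ bits. We assume that $\|e_i\|\le 2^L$ and that nonzero distances between vertices of $P$ are at least $2^{-L}$. Our algorithms take time polynomial in $n$ and $L$, and fail with exponentially small probability.

Our first result is a partial coloring theorem that assumes nothing about the facets.

\begin{theorem}\label{thm:partial}
Fix $\kappa\ge1$ and $\epsilon\in(0,1)$. There is a randomized polynomial time algorithm that, given a $k$-dimensional polytope $F$, a radius $r>0$ with $N(F,r)\le2^{\kappa k}$, a point $x\in F$ and a cost vector $c$, finds $y\in F$ with
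\[
\dim F(y)\le\epsilon k,\qquad \ip{c}{y}\le\ip{c}{x},\qquad \|y-x\|\le 2^{O(\kappa/\epsilon)}\cdot r .
\]
\end{theorem}

\noindent\emph{Remark:} Theorem~\ref{th:cube} is the case $F=[0,1]^n$. Indeed, its hypothesis implies that $K$ meets a Euclidean ball of radius $O_\alpha(\sqrt n)$ in volume $e^{-O_\alpha(n)}$. So $2^{O_\alpha(n)}$ translates of $K$ cover the cube, by Fact~\ref{fact:pack} below.

\medskip
Repeating the step leads to a vertex.

\begin{theorem}\label{thm:full}
Fix $\kappa\ge1$. Let $P$ be a polytope, and let $r_0,r_1,\dots$ be such that $N(F,r_i)\le2^{\kappa\dim F}$ for each face $F$ with $2^{i-1}<\dim F\le2^i$. There is a randomized polynomial time algorithm that, given $x\in P$ and $c$, finds a vertex $v$ of $P(x)$ with
\begin{equation}\label{eq:full}
\ip{c}{v}\le\ip{c}{x}\qquad\text{and}\qquad \|v-x\|\;\le\;2^{O(\kappa)}\sum_{i=0}^{\lceil\log_2\dim P\rceil}r_i .
\end{equation}
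It can also write $x$ as a convex combination of vertices that all obey this distance bound. It need not know the $r_i$.
\end{theorem}

\noindent{\bf $0/1$ Polytopes:} The following is our main result.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm that, given any $0/1$ polytope $P\subseteq\R^n$, any norm, a point $x\in P$ and a cost vector $c$, finds a vertex $v$ with
\[
\ip{c}{v}\le\ip{c}{x}\qquad\text{and}\qquad\|v-x\|\le O(\log n)\cdot\rho(P).
\]
It can also write $x$ as a convex combination of vertices within this distance. Moreover, if $\mu(P)$ is the least $r$ such that $N(F,r)\le2^{\dim F}$ for all faces $F$, then
\[
\mu(P)\;\le\;\rho(P)\;\le\;O(\log n)\cdot\mu(P).
\]
\end{theorem}

\noindent\emph{Remarks:} 1) The theorem covers perfect matchings in general graphs, common bases of two matroids, arborescences, unit-capacity flows and stable sets in perfect graphs. For the problem $\min\{\ip{c}{v}:Av\le b\}$ over the vertices of such a polytope, it gives cost at most the optimum and additive violation $O(\rho(P)\log n)$. There is no dependence on the number of rows of $A$.

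\noindent 2) For the cube we recover Theorem~\ref{th:dntt}, with the same factor.

\noindent 3) The sum in~\eqref{eq:full} cannot be improved in general (\S\ref{sec:combine}). It loses only a constant when the $r_i$ grow geometrically. When they are all equal it loses a logarithm, so we do not recover constant bounds such as the Koml\'os bound. We do not know whether $O(\log n)$ is the best factor that an efficient algorithm can achieve against $\rho(P)$.

\medskip
\noindent{\bf Applications:} The covering condition is easy to check, and it leads to several further results.

\smallskip\noindent\emph{Combining guarantees.} Any constant number of rounding theorems for the same $0/1$ polytope hold simultaneously, up to a factor $O(\log n)$. A cost-preserving theorem with one-sided error implies one with two-sided error, up to the same factor.

\smallskip\noindent\emph{Matroid bases.} In any norm, a fractional basis can be rounded at no extra cost with error $O(h_1+h_2+h_4+\cdots+h_n)$. We also extend the variance-sensitive bound of Theorem~\ref{th:bn} to all norms and all polytopes in the unit cube.

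\smallskip\noindent\emph{Spencer's theorem.} Suppose that moving along an edge of a $0/1$ polytope changes each of $m$ linear functions by at most $1$. Then every point can be rounded at no extra cost with error $O(\sqrt m)$.

\medskip
\noindent{\bf Overview of techniques:}
Let $K$ be the ball of radius $r$ and let $t$ be a large constant. We pick $z$ uniformly in $x+tK$ and minimize the cost over the points of $F$ within distance $tr$ of $z$. Since $x$ is feasible, the optimum $y$ is close to $x$ and costs no more.

It remains to see why $y$ lies on a small face. Group all possible centers $z\in F+tK$ by the face of $F$ on which their optimum lies. This gives a mixed subdivision of $F+tK$, a classical device for computing mixed volumes~\cite{Be92,HS95}. The cells that belong to $j$-dimensional faces have volume proportional to $t^{k-j}$. The set from which we draw $z$ has volume proportional to $t^k$. At $t=1$, the covering condition says that all cells together have volume $2^{O(k)}\vol(K)$. So for a constant $t$, the cells with $j>\epsilon k$ are too small to fill much of $x+tK$, wherever $x$ is. The number of faces plays no role.

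\section{Polytope Partial Rounding}\label{sec:partial}

This section proves Theorem~\ref{thm:partial}. We may assume that $k\ge1$. After a translation, $F$ lies in the space $\lin F$, which we identify with $\R^k$. Choose $R$ with $F\subseteq[-R/2,R/2]^n$, and set
\[
K:=\{b\in\lin F:\ \|b\|\le r,\ \|b\|_\infty\le R\},\qquad t:=\lceil2^{(\kappa+3)/\epsilon}\rceil .
\]
Then $K$ is a symmetric convex body, and $2^{\kappa k}$ translates of $K$ cover $F$. So the same number of translates of $2K$ cover $F+K$, and
\begin{equation}\label{eq:vol}
\vol(F+K)\;\le\;2^{(\kappa+1)k}\vol(K).
\end{equation}

\noindent{\bf The Algorithm:}
\begin{enumerate}
\item Sample $b_0$ uniformly from $K$ and set $z=x+tb_0$.
\item Return an optimal solution $y$ of
\begin{equation}\label{eq:lp}
\min\{\ip{c}{y}\ :\ y\in F,\ b\in K,\ y+tb=z\}.
\end{equation}
\end{enumerate}

\paragraph{Running Time.}
The first step is sampling from a convex body~\cite{DFK91} and the second is convex optimization~\cite{GLS}. Both can be done only to finite precision, while we need $y$ to lie exactly on a face. Appendix~\ref{app} deals with this, and also with ties in~\eqref{eq:lp}. For now we assume exact arithmetic, and that ties are broken in favor of a face of least dimension.

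\medskip
\noindent{\bf Analysis.} Everything follows from one volume estimate.

\begin{lemma}\label{lem:main}
Let $F$ be a polytope and $K$ a convex body in $\R^k$. Let $c\in\R^k$, $t\ge1$ and $j\ge0$. Call $z\in F+tK$ \emph{bad} if every optimal $y$ in~\eqref{eq:lp} has $\dim F(y)>j$. The bad points lie in a set of volume at most $t^{k-j}\vol(F+K)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:partial} from Lemma~\ref{lem:main}]
The pair $(x,b_0)$ is feasible in~\eqref{eq:lp}, so $\ip{c}{y}\le\ip{c}{x}$. Also $y-x=t(b_0-b)$, so $\|y-x\|\le2tr$. The point $z$ is uniform in a set of volume $t^k\vol(K)$. By the lemma with $j=\epsilon k$ and by~\eqref{eq:vol},
\[
\Pr[\dim F(y)>\epsilon k]\;\le\;\frac{t^{k-\epsilon k}\vol(F+K)}{t^k\vol(K)}\;\le\;2^{-(\kappa+3)k}\cdot2^{(\kappa+1)k}\;\le\;\frac14 .
\]
We can compute $\dim F(y)$, and repeat in case of failure.
\end{proof}

We turn to the lemma. Suppose first that $K$ is a polytope. Suppose also that $c$ is \emph{generic}, meaning that it is not orthogonal to any nonzero subspace of the form $\lin G\cap\lin H$, with $G$ a face of $F$ and $H$ a face of $K$. This excludes finitely many proper subspaces of cost vectors.

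Call nonempty faces $G$ of $F$ and $H$ of $K$ \emph{compatible} if, for some $w\in\R^k$, every point of $G$ minimizes $\ip{c-w}{\cdot}$ over $F$ and every point of $H$ maximizes $\ip{w}{\cdot}$ over $K$. This notion does not involve $t$.

\begin{cl}\label{cl:dual}
A feasible pair $(y,b)$ is optimal in~\eqref{eq:lp} if and only if $F(y)$ and $K(b)$ are compatible.
\end{cl}
\begin{proof}
Attach a multiplier $w$ to the equation $y+tb=z$. By linear programming duality, $(y,b)$ is optimal if and only if, for some $w$, it minimizes $\ip{c-w}{y}-t\ip{w}{b}$ over $F\times K$. A linear function that is minimized or maximized at a point of a polytope is constant on the smallest face containing that point.
\end{proof}

\begin{cl}\label{cl:unique}
If $G$ and $H$ are compatible, then $\lin G\cap\lin H=\{0\}$. For every $z\in F+tK$, the program~\eqref{eq:lp} has a unique optimum.
\end{cl}
\begin{proof}
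The vector $c-w$ is orthogonal to $\lin G$, and $w$ is orthogonal to $\lin H$. So $c$ is orthogonal to their intersection, which is therefore $\{0\}$.

Let $(y,b)$ and $(y',b')$ be optimal. Their midpoint is optimal too, so its faces $G$ and $H$ are compatible. These faces contain $y,y'$ and $b,b'$ respectively. Hence $y-y'=t(b'-b)$ lies in $\lin G\cap\lin H$ and is zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Keep the two assumptions for the moment. For compatible $G$ and $H$, define the cell
\[
C_t(G,H):=\relint G+t\cdot\relint H .
\]
By the two claims, $z$ lies in this cell exactly when the optimum of~\eqref{eq:lp} has $F(y)=G$ and $K(b)=H$. So the cells partition $F+tK$. This holds for every $t\ge1$, with the same list of pairs $(G,H)$.

Since $\lin G\cap\lin H=\{0\}$, a cell has positive volume only if $\R^k=\lin G\oplus\lin H$. In that case consider the linear map that fixes $\lin G$ and multiplies $\lin H$ by $t$. It has determinant $t^{k-\dim G}$ and takes $C_1(G,H)$ to a translate of $C_t(G,H)$. Summing over compatible pairs, the bad points have volume
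\[
\sum_{(G,H):\ \dim G>j}t^{k-\dim G}\vol(C_1(G,H))\;\le\;t^{k-j}\sum_{(G,H)}\vol(C_1(G,H))\;=\;t^{k-j}\vol(F+K).
\]

Now let $K$ and $c$ be arbitrary. Take polytopes $K_1\supseteq K_2\supseteq\cdots$ with intersection $K$, and vectors $c_m\to c$ with $c_m$ generic for $K_m$. Fix $z\in F+tK$ and let $y_m$ be the optimum for $(K_m,c_m)$. Every limit point of $(y_m)$ is feasible for $K$. It is optimal for $(K,c)$, because $\ip{c_m}{y_m}\le\ip{c_m}{y}$ for every $y$ feasible for $K$. The union of the faces of $F$ of dimension at most $j$ is closed. So if $z$ is bad for $(K,c)$, then it is bad for $(K_m,c_m)$ for all large $m$. Since $\vol(F+K_m)\to\vol(F+K)$, Fatou's lemma gives the bound.
\end{proof}

\section{Applications}

We will use the standard packing bound.

\begin{fact}\label{fact:pack}
Let $A\subseteq\R^k$ be compact and let $T$ be a symmetric convex body. Then $A$ is covered by at most $\vol(A+T/2)/\vol(T/2)$ translates of $T$ centered in $A$.
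\end{fact}
\begin{proof}
Take a maximal set of points of $A$ around which the translates of $T/2$ are disjoint.
\end{proof}

\subsection{Rounding to a Vertex}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
While the current point is not a vertex, apply Theorem~\ref{thm:partial} with $\epsilon=1/2$ to its smallest face $F$. The dimension at least halves in each round, so each range $(2^{i-1},2^i]$ occurs at most once. The cost never rises, and the errors add up to~\eqref{eq:full}.

We do not need $r_i$ as input. If the norm vanishes on $\lin F$, every radius works and the error is zero. Otherwise $F$ contains a segment of length at least $2^{-L}$, so $r_i\ge2^{-L-\kappa n-1}$. We try all powers of two between this value and an upper bound on twice the diameter of $F$, and keep the closest valid output.

For the convex combination we use the method of Carr and Vempala~\cite{CV02}. Let $V$ be the set of vertices that obey the distance bound. Consider the system $\ip{c}{v-x}\ge1$ for all $v\in V$, in the unknown $c$. For any $c$, the algorithm above returns a violated inequality. With this separation oracle, the ellipsoid method finds polynomially many $v\in V$ whose inequalities are already infeasible~\cite{GLS}. By Farkas' lemma $x$ lies in their convex hull, and a linear program finds the coefficients.
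\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be a face of dimension $k$. Some $k$ coordinates determine a point in the affine hull of $F$, so $F$ has at most $2^k$ vertices. Every point of $F$ is within distance $\rho(P)$ of one of them. Hence $\mu(P)\le\rho(P)$. Now apply Theorem~\ref{thm:full} with $\kappa=1$ and all $r_i=\mu(P)$. Its output is a vertex of $P(x)$ within distance $O(\log n)\cdot\mu(P)$ of $x$, which proves all the assertions.
\end{proof}

\subsection{Combining Rounding Guarantees}\label{sec:combine}

Two rounding algorithms usually return different vertices, and in general neither vertex has both guarantees. Covers, however, can be intersected.

\begin{corollary}\label{cor:combine}
Fix $q$. Let a $0/1$ polytope $P$ have rounding error at most $\rho_j>0$ in the norm $\|\cdot\|_{(j)}$, for $j=1,\dots,q$. Given $x\in P$ and $c$, one can efficiently find a vertex $v$ with $\ip{c}{v}\le\ip{c}{x}$ and $\|v-x\|_{(j)}\le2^{O(q)}\rho_j\log n$ for all $j$.
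\end{corollary}
\begin{proof}
Use the norm $\max_j\|\cdot\|_{(j)}/\rho_j$. Label each point of a $k$-dimensional face by its nearest vertex in that face for each of the $q$ norms. There are at most $2^{qk}$ labels, and points with the same label are within distance $2$. Apply Theorem~\ref{thm:full} with $\kappa=q$.
\end{proof}

The logarithm is necessary here, and hence also in Theorem~\ref{thm:full}. On the cube, the prefix sums of one permutation have rounding error at most $1$. Newman, Neiman and Nikolov~\cite{NNN12} gave three permutations for which every signing has a prefix sum of size $\Omega(\log n)$.

Many results from iterated rounding bound only the amount by which packing constraints are exceeded. They give no direct bound on $\rho(P)$, but they still imply the covering condition.

\begin{theorem}\label{thm:onesided}
Let $P$ be a $0/1$ polytope, and let $Q$ be a closed convex set with $0$ in its interior. Suppose that for all $x\in P$ and all $c$ there is a vertex $v\in x+Q$ with $\ip{c}{v}\le\ip{c}{x}$. Then the algorithm of Theorem~\ref{thm:full}, run with the norm whose unit ball is $Q\cap-Q$, has error $O(\log n)$.
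\end{theorem}
\begin{proof}
By separation, each $x\in P$ is a convex combination of vertices in $x+Q$. Fix a face $F$ of dimension $k$. We show that $N(F,1)\le24^k$.

The average of $\vol((F-g)\cap(g-F))$ over $g\in F$ equals $2^{-k}\vol(F)$. Choose $g$ so that $S:=(F-g)\cap(g-F)$ has at least this volume. Let $\delta$ be uniform in $S$. Given $\delta$, draw vertices $U^+$ and $U^-$ of $F$ with means $g+\delta$ and $g-\delta$, such that $U^\pm-g\mp\delta\in Q$. Since $S$ is symmetric, $\E U^\pm=g$.

Let $u=(u^+,u^-)$ be a value that the pair takes with probability $p_u>0$. There are at most $4^k$ such values. The set
\[
S_u:=\{\delta\in S:\ u^+-g-\delta\in Q,\ \ u^--g+\delta\in Q\}
\]
is convex, and its volume is at least $p_u\vol(S)$. If $\delta_u\in S_u$ for each $u$, then averaging the two conditions shows that $\mp\sum_up_u\delta_u\in Q$. So the Minkowski sum $\sum_up_uS_u$ lies in $T:=S\cap Q\cap-Q$. By the Brunn--Minkowski inequality,
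\[
\vol(T)\;\ge\;\prod_u\vol(S_u)^{p_u}\;\ge\;\vol(S)\prod_up_u^{p_u}\;\ge\;4^{-k}\vol(S)\;\ge\;8^{-k}\vol(F).
\]
As $T\subseteq F-g$, we have $\vol(F+T/2)\le(3/2)^k\vol(F)$. Fact~\ref{fact:pack} now gives $N(F,1)\le3^k\cdot8^k$.
\end{proof}

\subsection{Matroid Bases in Any Norm}

Let $P$ be the independent set polytope or the base polytope of a matroid. If $y\in P$ has $f$ fractional coordinates, then
\begin{equation}\label{eq:rank}
\dim P(y)\ge f/2 .
\end{equation}
This is the rank count used in~\cite{BN16}. The tight rank constraints are spanned by a chain of sets~\cite{LRS11}. Each difference of consecutive sets has an integral sum, so it contains either no fractional coordinate or at least two.

\begin{theorem}\label{thm:matroid}
For any matroid and any norm, a fractional basis $x$ can be rounded efficiently to a basis $v$ with $\ip{c}{v}\le\ip{c}{x}$ and
\[
\|v-x\|\;\le\;O(1)\sum_{i=0}^{\lceil\log_2n\rceil}h_{2^i}\;\le\;O(\log n)\cdot h_n .
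\]
\end{theorem}
\begin{proof}
By~\eqref{eq:rank}, a face $F$ of dimension $k$ lies in a face of the cube of dimension at most $2k$. By~\cite{LSV86}, balls of radius $h_{2k}\le2h_k$ around the vertices of that cube face cover it. So $N(F,4h_k)\le4^k$, and Theorem~\ref{thm:full} applies with $\kappa=2$.
\end{proof}

Thus any bound on $h_s$ that grows like a positive power of $s$ survives a matroid constraint, up to a constant factor. For prefix sums with weights in $[0,1]$ we have $h_n\le1$, and we recover the $O(\log n)$ bound for prefix-constrained bases from~\cite{BLRT26}.

The factor $\log n$ in Theorem~\ref{thm:matroid} is tight. Take the three permutations of~\cite{NNN12}, with a dummy element added if $n$ is odd. The prefix sums of the first two define a norm with $h_n=O(1)$: pair up consecutive elements in each order and two-color the union of the two matchings. Let a basis contain one element from each consecutive pair of the third permutation. Every basis balances the third permutation, so it is at distance $\Omega(\log n)$ from $(\frac12,\dots,\frac12)$.

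\paragraph{Errors that depend on the fractional point.}
The error in Theorem~\ref{th:bn} shrinks when $x$ is close to integral. This feature needs no matroid structure. Let $s_i=\min\{x_i,1-x_i\}$ and $B_x=\prod_i[-s_i,s_i]$.

\begin{theorem}\label{thm:local}
Fix $\kappa\ge1$ and $\epsilon\in(0,1)$. Let $P\subseteq[0,1]^n$ be any polytope, let $x\in P$ have $f$ fractional coordinates, and suppose that $N(B_x,r)\le2^{\kappa f}$. Given $r$, $c$ and a subspace $Z$ of codimension $q$, one can efficiently find $y\in P(x)$ with
\[
\dim P(y)\le\epsilon f+q+1,\qquad y-x\in Z,\qquad\ip{c}{y}\le\ip{c}{x},\qquad\|y-x\|\le O_{\kappa,\epsilon}(r).
\]
\end{theorem}
\begin{proof}
The integral coordinates of $x$ are constant on $P(x)$. For a fractional coordinate, let $w_i(y)=y_i/s_i$ if $x_i\le1/2$, and $w_i(y)=(1-y_i)/s_i$ otherwise. Then $w_i\ge0$ on $P$ and $w_i(x)=1$. Define
\[
F:=\Big\{y\in P(x):\ y-x\in Z,\ \ \sum_iw_i(y)=f\Big\}.
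\]
On $F$, the vector $(\lfloor w_i(y)\rfloor)_i$ takes at most $\binom{2f}{f}\le4^f$ values. So $4^f$ translates of $B_x$ cover $F$, and $N(F,2r)\le2^{(\kappa+2)f}$.

If $\dim F\le\epsilon f$, take $y=x$. Otherwise apply Theorem~\ref{thm:partial} to $F$, with $(\kappa+2)/\epsilon$ in place of $\kappa$. In both cases $\dim F(y)\le\epsilon f$. The face $F(y)$ is cut out of $P(y)$ by $q+1$ equations through the relative interior point $y$. Hence $\dim P(y)\le\dim F(y)+q+1$.
\end{proof}

\begin{corollary}\label{cor:bn}
Let $P\subseteq[0,1]^n$ be any polytope, let $x\in P$ have $f$ fractional coordinates, and let $\lambda_j\ge0$ satisfy $\sum_je^{-\lambda_j^2/16}\le f/16$. One can efficiently find $y\in P(x)$ with $\dim P(y)\le f/4+1$, $\ip{c}{y}\le\ip{c}{x}$ and $|\ip{a_j}{y-x}|\le O(\lambda_j)\sqrt{W_j(x)}$ for all $j$.
\end{corollary}
\begin{proof}
Constraints with $W_j(x)=0$ are constant on $P(x)$, so we drop them. At most $f/8$ constraints have $\lambda_j\le3$. Let $Z$ be the subspace orthogonal to these. Define the norm as the maximum of $|\ip{a_j}{\cdot}|/(\lambda_j\sqrt{W_j(x)})$ over the others.

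Rescale the fractional coordinates so that $B_x=[-1,1]^f$, and let $T$ be the intersection of $B_x$ with the unit ball. By \v{S}id\'ak's lemma~\cite{Si67}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So $T$ has Gaussian measure, and hence volume, at least
\[
(2/3)^f\prod_{j:\ \lambda_j>3}\big(1-2e^{-\lambda_j^2/2}\big)\;\ge\;2^{-O(f)} .
\]
Fact~\ref{fact:pack} gives $N(B_x,1)\le2^{O(f)}$. Apply Theorem~\ref{thm:local} with $\epsilon=1/8$.
\end{proof}

For a matroid polytope, \eqref{eq:rank} shows that this $y$ has at most $f/2+2$ fractional coordinates. This is the guarantee of Theorem~\ref{th:bn} up to the value of $K_0$, without the additive term and with no increase in cost.

\subsection{Spencer's Theorem for $0/1$ Polytopes}

An \emph{edge vector} of $P$ is the difference of two adjacent vertices. For perfect matchings these are signed alternating cycles. By considering midpoints of edges, $\rho(P)\ge\|u\|/2$ for every edge vector $u$. Conversely, it suffices to balance edge vectors. Let $\disc_k(P)$ be the maximum of $\min_\pm\|\sum_i\pm u_i\|$ over all sets of at most $k$ linearly independent edge vectors. For the cube this is $h_k$.

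\begin{theorem}\label{thm:edges}
For any $0/1$ polytope $P$ and any norm, a point $x\in P$ can be rounded efficiently to a vertex $v$ with $\ip{c}{v}\le\ip{c}{x}$ and
\[
\|v-x\|\;\le\;O(1)\sum_{i=0}^{\lceil\log_2\dim P\rceil}\disc_{2^i}(P).
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:full}, it suffices to cover each $k$-dimensional face $F$ by $2^{O(k)}$ balls of radius $\disc_k(P)$. The edge vectors of $F$ span $\lin F$. Let $D$ be the origin-centered ellipsoid of least volume that contains them. Let $|\cdot|$ be the Euclidean norm with unit ball $D$, and measure volume accordingly. We build the cover in three stages.

First, every $y\in F$ has a vertex $v$ of $F$ with $|v-y|\le\sqrt k$. To see this, choose a set $I$ of $k$ coordinates that determine a vector in $\lin F$, and put $\phi(y)=\sum_{i\in I}y_i(1-y_i)\le k/4$. While $y$ is not a vertex, take an edge vector $u$ of $F(y)$. Move to one of the two ends of the chord of $F$ through $y$ in direction $u$, with probabilities that give the step $\tau u$ mean zero. Each step lowers the dimension of the face. The vector $u$ is integral and nonzero on $I$, so
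\[
\E|\tau u|^2\;\le\;\E\tau^2\;\le\;\E\tau^2\sum_{i\in I}u_i^2 .
\]
The right side is the expected decrease of $\phi$. The steps form a martingale, so the final vertex has $\E|v-y|^2\le k/4$. Thus $2^k$ translates of $\sqrt k\,D$ cover $F$.

Second, we follow Dvoretzky and Rogers~\cite{DR50}. By John's theorem, the identity is a nonnegative combination of matrices $uu^{T}$, for edge vectors $u$ with $|u|=1$, whose weights sum to $k$. Taking traces, for any subspace of dimension $i$, one such $u$ has squared distance at least $(k-i)/k$ from it. Choosing greedily gives $u_1,\dots,u_k$ for which
\[
\Pi:=\Big\{\sum_i\alpha_iu_i:\ |\alpha_i|\le1/2\Big\}
\]
has volume at least $\sqrt{k!/k^k}\ge e^{-k/2}$. A uniform point of $\Pi$ has expected squared length $k/12$. So $\Pi\cap\sqrt k\,D$ has volume at least $e^{-k/2}/2$. Since $\vol(\sqrt k\,D)\le(2\pi e)^{k/2}$, Fact~\ref{fact:pack} covers $\sqrt k\,D$ by $2^{O(k)}$ translates of $\Pi$.

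Third, by~\cite{LSV86}, every point of $\Pi$ is within distance $\disc_k(P)$, in the norm $\|\cdot\|$, of one of its $2^k$ corners.
\end{proof}

\begin{corollary}\label{cor:spencer}
Let $P$ be a $0/1$ polytope. Let $A$ have $m$ rows, with $\|Au\|_\infty\le1$ for every edge vector $u$, and let $d=\min\{m,\dim P\}$. Any $x\in P$ can be rounded efficiently to a vertex $v$ with $\ip{c}{v}\le\ip{c}{x}$ and
\[
\|A(v-x)\|_\infty\;\le\;O\big(\sqrt{d\log(2m/d)}\big)\;\le\;O(\sqrt m).
\]
\end{corollary}
\begin{proof}
First move to a cheapest extreme point of $\{y\in P:Ay=Ax\}$. It lies on a face of $P$ of dimension at most $d$. Spencer's theorem~\cite{Sp85} says that any $k\le m$ vectors in $[-1,1]^m$ have a signed sum of $\ell_\infty$ norm $O(\sqrt{k\log(2m/k)})$. Apply Theorem~\ref{thm:edges} to that face. The sum of these bounds is dominated by its last term.
\end{proof}

\appendix

\section{Useful Facts on Finite Precision}\label{app}

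Call a number \emph{tiny} if it equals $2^{-p(n,L)}$ for a polynomial $p$ of our choice. An optimization oracle for a rational polytope lets us do the following in polynomial time~\cite{GLS}: separate over it, compute and optimize over the smallest face containing a rational point, and write such a point as a convex combination of at most $n+1$ vertices.

\begin{fact}\label{fact:stable}
Let $Y\subseteq[-R,R]^n$ be compact and let $\gamma,s,\zeta>0$. Let $c'$ be uniform in $c+[-\gamma,\gamma]^n$. With probability at least $19/20$, the points of $Y$ whose $c'$-cost is within $\zeta$ of the minimum form a set of $\ell_\infty$-diameter at most $20nRs/\gamma+2\zeta/s$.
\end{fact}
\begin{proof}
The function $g(c')=\min_{y\in Y}\ip{c'}{y}$ is concave, with partial derivatives in $[-R,R]$. Let
\[
\Delta_i=2g(c')-g(c'+se_i)-g(c'-se_i)\ge0 .
\]
The integral of $\Delta_i$ along a line in direction $e_i$ is $s^2$ times the total change of slope on that line, so it is at most $2Rs^2$. Hence $\E\Delta_i\le Rs^2/\gamma$. A $\zeta$-optimal point $y$ satisfies $g(c'\pm se_i)\le g(c')+\zeta\pm sy_i$. This confines $y_i$ to an interval of length $(\Delta_i+2\zeta)/s$. Apply Markov's inequality to $\sum_i\Delta_i$.
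\end{proof}

\begin{fact}\label{fact:snap}
There is a polynomial $p_0(n,L)$ with the following property. If $\hat y\in F$ is within $\ell_\infty$-distance $\eta$ of a face $G$, then in any convex combination of vertices equal to $\hat y$, each vertex outside $G$ has weight at most $2^{p_0}\eta$.
\end{fact}
\begin{proof}
The face $G$ is defined by a valid inequality of polynomial size. Its slack is at most $2^{\mathrm{poly}}\eta$ at $\hat y$, and at least $2^{-\mathrm{poly}}$ at each vertex outside $G$.
\end{proof}

\paragraph{One step.}
We now implement the algorithm of \S\ref{sec:partial}. If $x$ does not minimize $c$ over $F$, first move it a tiny fraction of the way to an optimal vertex. This saves $2^{-\mathrm{poly}}$ in cost, and we make all later losses smaller than this saving.

Sample $b_0$ within total variation distance $1/20$ of uniform~\cite{DFK91}. Independently, choose $c'$ as in Fact~\ref{fact:stable} with $\gamma$ tiny. The digits of both are generated as needed. Let $Y=F\cap(z-tK)$. A uniform $b_0$ lies in $(1-\frac1{20k})K$ with probability at least $19/20$. In that case $Y$ contains $x+\lambda(F-x)$ for a tiny $\lambda$, and so contains a known ball of tiny radius in the affine hull of $F$. The ellipsoid method then finds $\hat y\in Y$ that is $\zeta$-optimal for $c'$, for any tiny $\zeta$.

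By Lemma~\ref{lem:main} for $c'$ and by Fact~\ref{fact:stable}, with probability at least $1-\frac14-\frac3{20}>\frac12$ the point $\hat y$ is within any prescribed tiny distance $\eta$ of a face $G$ of dimension at most $\epsilon k$. Write $\hat y$ as a convex combination of at most $n+1$ vertices. Delete those of weight at most $2^{p_0}\eta$ and rescale the rest. By Fact~\ref{fact:snap} the result $y$ lies in $G$. It differs from $\hat y$ by a tiny amount, so $\|y-x\|\le3tr$.

The perturbation and the deletion add a tiny amount of cost, which the initial saving covers. If $x$ was already optimal for $c$, there is no saving. But then, for small enough $\gamma$ and $\zeta$, every vertex that is not optimal for $c$ has weight below the threshold and is deleted. In both cases $\ip{c}{y}\le\ip{c}{x}$.

\paragraph{Iteration.}
In Theorem~\ref{thm:full}, after each round we write the current point as a convex combination of vertices of its face and round the weights to a fixed polynomial number of bits. This keeps the point in that face and stops the numbers from growing. It changes the cost and the error by tiny amounts. The final vertex $v$ thus satisfies $\ip{c}{v-x}\le\delta$ for a tiny $\delta$. Since $\ip{c}{v-x}$ is a rational number of polynomial size, a small enough $\delta$ gives $\ip{c}{v}\le\ip{c}{x}$.

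\end{document}
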